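# A Jacquet–Langlands principle for blocks of reductive $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dat's functoriality principle predicts that a quasi-split $p$-adic group and an inner form have equivalent categories of representations above an inertial parameter, provided all extensions of this parameter are relevant for the inner form. We prove this for arbitrary reductive groups and their extended pure inner forms when the centralizer of the parameter is connected. The result holds in every residue characteristic, with $\ell$-adic and with integral coefficients. For a disconnected centralizer we obtain a pair of faithful, exact, biadjoint functors. The functors come from vector bundles on the stack of Langlands parameters, and no types are used.

**Contents.** 1. Main statements. 2. Details and proofs.

## 1 Main statements

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. Let $\ell\ne p$ be a prime, and let $\mathbf G$ be a quasi-split connected reductive group over $F$.

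Dat [D1] proposed that the part of the category of smooth representations lying above an inertial parameter $\phi$ is governed by the centralizer of $\phi$ in the dual group. He proved this for products of general linear groups over $\overline{\mathbb Q}_\ell$, and stated expectations for other groups and for integral coefficients. One of these, at the end of [D1, 1.3.2], compares a group with its inner forms. It asks that the Jacquet–Langlands correspondence be an equivalence of categories whenever relevance raises no obstruction.

The usual method for producing such equivalences is to construct types on both sides and compare Hecke algebras. For a general group this requires restrictions on $p$, and over $\overline{\mathbb Z}_\ell$ blocks are not described by affine Hecke algebras. Here the equivalences are constructed on the dual side, through the spectral action of Fargues and Scholze [FS].

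### 1.1 Functoriality between inner forms

**1.1.1** *Inner forms and relevance.* — Put $Z_{\mathbf G}=Z(\hat{\mathbf G})^{W_F}$. By Kottwitz, each character $\kappa\in X^*(Z_{\mathbf G})$ defines an extended pure inner form of $\mathbf G$. We write $G_\kappa$ for its group of $F$-points, so that $G_0=\mathbf G(F)$. All pure inner forms arise in this way, and so do all inner forms if the center of $\mathbf G$ is connected.

Let $\nu_\kappa$ be the $W_F$-invariant rational character of $\hat{\mathbf G}$ that agrees with $\kappa$ on the maximal subtorus $Z_{\mathbf G}^\circ$. A Levi subgroup $\mathbf M$ transfers to $G_\kappa$ if and only if $\kappa$ extends to a character $\kappa_M$ of $Z_{\mathbf M}$ with $\nu_{\kappa_M}=\nu_\kappa|_{\hat{\mathbf M}}$. This extension is unique, since $Z_{\mathbf M}=Z_{\mathbf G}Z_{\mathbf M}^\circ$. An $L$-parameter is *relevant* for $G_\kappa$ if every Levi subgroup through which it factors transfers to $G_\kappa$.

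**1.1.2** *The categories.* — We consider two settings, both taken from [D1].

- **(a)** $K_F=I_F$ is the inertia group and $\Lambda=\overline{\mathbb Q}_\ell$.
- **(b)** $K_F=I_F^{(\ell)}$ is the kernel of $I_F\to\mathbb Z_\ell(1)$ and $\Lambda=\overline{\mathbb Z}_\ell$.

Whenever $\ell$ is not invertible in the coefficients, we assume that $\ell\nmid|\pi_0(Z(\mathbf G))|$, as in [FS, X.0.1]. This is no condition if the center is connected.

Let $\phi:K_F\to{}^L\mathbf G(\overline{\mathbb Q}_\ell)$ be a parameter that extends to $W_F$, and let $C_\phi$ be its centralizer in $\hat{\mathbf G}$. The parameters extending a conjugate of $\phi$ form an open and closed substack $X_\phi$ of the stack $X_{\mathbf G}$ of $L$-parameters over $\Lambda$. Its idempotent cuts out a direct factor $\mathrm{Rep}_\phi(G_\kappa)$ of the category of smooth $\Lambda G_\kappa$-modules. This factor is a product of blocks. It contains an irreducible representation exactly when the Fargues–Scholze parameter of that representation restricts to $\phi$.

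Say that $\phi$ is *fully relevant* for $G_\kappa$ if all its extensions to $L$-parameters over $\overline{\mathbb Q}_\ell$ are relevant for $G_\kappa$. This is condition (R) of [D1] for the identity of ${}^L\mathbf G$.

**1.1.3 Theorem.** — *In either setting, suppose that $\phi$ is fully relevant for $G_\kappa$. For every $\alpha\in X^*(Z_{\mathbf G})$ there are exact $\Lambda$-linear functors*
$$\mathrm{JL}:\mathrm{Rep}_\phi(G_\alpha)\rightleftarrows\mathrm{Rep}_\phi(G_{\alpha+\kappa}):\mathrm{LJ}$$
*with the following properties.*

1. *They are adjoint on both sides, and the identity functor is a direct summand of each composite.*
2. *They preserve cuspidality and are linear over $\mathcal O(X_{\mathbf G})$. In particular they preserve Fargues–Scholze parameters.*
3. *If $C_\phi$ is connected, or more generally if $C_\phi=C_\phi^\circ Z_{\mathbf G}$, they are inverse equivalences of abelian categories.*

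Here "cuspidal" means that all proper Jacquet modules vanish. In case 3 and setting (b), one obtains compatible bijections between irreducible representations over $\overline{\mathbb Q}_\ell$ and over $\overline{\mathbb F}_\ell$. These bijections preserve decomposition numbers and Ext groups, and the two categories have isomorphic integral centers.

**1.1.4** *Examples.*

i) Let $\mathbf G=\mathrm{GL}_n$ and $G_\kappa=\mathrm{GL}_m(D)$, with $D$ of degree $d$. Write $\phi=\bigoplus\tau_i^{\oplus e_i}$, where each $\tau_i$ is the sum of one $W_F$-orbit of irreducible representations of $K_F$. The centralizer is connected, and $\phi$ is fully relevant exactly when $d$ divides every $\dim\tau_i$. The corresponding $\overline{\mathbb Z}_\ell$-blocks of $\mathrm{GL}_n(F)$ and $\mathrm{GL}_m(D)$ are then equivalent, for every $\ell\neq p$.

ii) For $\mathbf G=\mathrm{SO}_{2n+1}$, connectedness is not needed. *If $\phi$ is fully relevant for the non-split form, then the categories $\mathrm{Rep}_\phi$ of the split and the non-split form are equivalent.* This is proved in 2.4.5, for all $\ell\ne p$, including $p=2$ and $\ell=2$.

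iii) The prediction of [D1] does need some hypothesis on $C_\phi$ in general. Take $p=2$, $\mathbf G=\mathrm{SL}_2$ and $K_F=I_F$. Let $\phi:I_F\to\mathrm{PGL}_2$ come from a totally ramified biquadratic extension. It has four extensions, all discrete. By [LL], each of the four packets has four elements for $\mathrm{SL}_2(F)$ and one for $\mathrm{SL}_1(D)$. The two categories therefore have $16$ and $4$ simple objects.

### 1.2 Exact functors from the spectral action

A vector bundle $\mathcal E$ on $X_{\mathbf G}$ acts on the derived category $D(\mathrm{Bun}_{\mathbf G})$ of sheaves on the stack of $\mathbf G$-bundles on the Fargues–Fontaine curve. We write $A\mapsto\mathcal E*A$ for this action. Extension by zero from the basic locus embeds $\prod_\alpha D(G_\alpha)$ in $D(\mathrm{Bun}_{\mathbf G})$. In general $\mathcal E*$ preserves neither this subcategory nor its $t$-structure. We isolate bundles that preserve both.

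**1.2.1** *Central bundles.* — All our bundles have quasi-compact support. Suppose first that the coefficients are $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. A representation $V$ of $\hat{\mathbf G}$ defines a bundle $\underline V$ on $X_{\mathbf G}$.

- We call $\mathcal E$ *tilting* if it is a direct summand of $\underline V$ for some tilting module $V$. Over $\overline{\mathbb Q}_\ell$ this is automatic.
- We call $\mathcal E$ *central of degree $\kappa$* if $Z_{\mathbf G}$ acts on it through $\kappa$ and, at each geometric point $\varphi$, every cocharacter $y$ of $\mathrm{Aut}(\varphi)$ acts on the fiber with the single weight $\langle\nu_\kappa,y\rangle$.

Over $\overline{\mathbb Z}_\ell$, we ask that these conditions hold over both $\overline{\mathbb Q}_\ell$ and $\overline{\mathbb F}_\ell$.

**Theorem.** — *With coefficients $\overline{\mathbb Q}_\ell$, $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Z}_\ell$, let $\mathcal E$ be tilting and central of degree $\kappa$. Then $\mathcal E*$ restricts to exact functors $\mathrm{Rep}(G_\alpha)\to\mathrm{Rep}(G_{\alpha+\kappa})$ between the abelian categories of smooth representations. These functors preserve cuspidality.*

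The proof also shows that, over a field, they commute with Jacquet functors. Here is a consequence that holds for every $\phi$.

**1.2.2 Corollary.** — *The tensor category of representations of $\pi_0(C_\phi)$ on finite free $\Lambda$-modules acts on $\prod_\alpha\mathrm{Rep}_\phi(G_\alpha)$ by exact functors.*

Dat's conjectural model [D1, 1.3.3] involves disconnected groups built from $\pi_0(C_\phi)$. It leads one to expect such an action, by twisting.

**1.2.3** *On the proofs.* — There are three steps.

1. The action of a central tilting bundle commutes with geometric constant terms (2.1). By induction on Levi subgroups, it preserves the basic locus and is exact up to cuspidal representations.
2. A vanishing theorem for spaces of local shtukas removes the cuspidal error terms (2.2 and 2.3).
3. Full relevance produces a central tilting bundle of rank $[C_\phi:C_\phi^\circ Z_{\mathbf G}]$ on $X_\phi$ (2.4).

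**1.2.4** *Earlier work.* — Over $\overline{\mathbb Q}_\ell$, the existence of an equivalence in Example i) follows from the Hecke algebra computations of [BK] and [SS]. For supercuspidal blocks of $\mathrm{GL}_n$ and $D^\times$, an integral correspondence is realized in the Lubin–Tate tower in [D2]. The integral equivalences of [D3], [Ch] and [DF] go in another direction: they reduce to unipotent blocks or to depth zero, for linear or tame groups.

Letting representations of a centralizer act through the spectral action is a known idea. It is used for supercuspidal parameters in [FS, X.2], [ALB] and [BHN], and for certain generic parameters of $\mathrm{GL}_n$ in [Ng] and [Zo]. Our components $X_\phi$ satisfy no genericity condition. They contain parameters with monodromy and, modulo $\ell$, support cuspidal representations that are not supercuspidal.

The filtration of 2.1.2 is modeled on [BG] and [FS, IX.7]. It appears for Borel subgroups in [Ham], and a general treatment is announced in [HHS]. The idea of deducing exactness from Artin vanishing and duality goes back to Fargues and Hansen [Han]; see [Ya] for recent cases of the related Stein conjecture. Anschütz and Le Bras [ALB, Rem. 7.10] suggested using the embedding of a shtuka space in a perfectoid ball.

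**1.2.5** *What is not proved.* — We do not obtain the reduction to unipotent blocks for general groups. The compatibility in Theorem 1.1.3 concerns semisimple parameters, which are the ones that [FS] provides.

## 2 Details and proofs

*Notation.* We use the six-functor formalism of [S3], with coefficients as in [HHS, Notation]. For torsion coefficients it is that of [S2], and on $\mathrm{Bun}_{\mathbf G}$ it recovers the category of [FS]. We write $j$ for the open immersion of the basic locus and $k=\overline{\mathbb F}_\ell$.

By [FS, X.0.1], the spectral action is monoidal, and $\underline V$ acts as the Hecke operator $T_V$. For a representation $W$ of $({}^L\mathbf G)^I$, the tautological action of $W_F^I$ on $\underline W$ induces the usual one on $T_W$. The category $D(\mathrm{Bun}_{\mathbf G})$ is a product of factors indexed by the connected components of $X_{\mathbf G}$ [FS, IX.5].

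We index the components of $\mathrm{Bun}_{\mathbf G}$ so that $T_V$ adds $\kappa$ when $Z_{\mathbf G}$ acts on $V$ by $\kappa$. The sign in this convention does not affect relevance.

Until 2.3.2, the coefficient ring $\Lambda$ is $k$ or $\overline{\mathbb Q}_\ell$.

### 2.1 Constant terms and the basic locus

Let $W$ be a representation of $({}^L\mathbf G)^I$ and let $(\gamma_i)\in W_F^I$. Given $\hat{\mathbf G}$-equivariant maps $a:V\to W$ and $b:W\to V$, we get an endomorphism $b\circ(\gamma_i)\circ a$ of $\underline V$. A sum of such endomorphisms will be called an *excursion morphism*.

**2.1.1 Lemma.** — *Let $V$ be tilting, and let $Y\subset X_{\mathbf G}$ be open, closed and quasi-compact. Every endomorphism of $\underline V|_Y$ is the restriction of an excursion morphism.*

*Proof.* We may assume that $Y=Z^1(W_F/P,\hat{\mathbf G})/\hat{\mathbf G}$, with $P$ open in wild inertia. By [FS, VIII.5.1], the ring of functions on this cocycle scheme is the sifted homotopy colimit, in $\mathrm{IndPerf}(B\hat{\mathbf G})$, of the rings $\mathcal O(Z^1(F_n,\hat{\mathbf G}))$. Here $F_n$ runs over free groups mapping to a discretization of $W_F/P$. These rings and $\mathrm{End}(V)$ have good filtrations, so their tensor products have no higher cohomology. The given endomorphism therefore comes from an equivariant function $f(g_1,\dots,g_n)$ on some $Z^1(F_n,\hat{\mathbf G})$, with values in $\mathrm{End}(V)$.

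The function $f(g_1g_0^{-1},\dots,g_ng_0^{-1})\,g_0$ is equivariant for left and right diagonal multiplication by $\hat{\mathbf G}$. It is thus a matrix coefficient $b\circ(g_0,\dots,g_n)\circ a$. Take $\gamma_0=1$, and let the other $\gamma_i$ be the images of the generators of $F_n$. ∎

Let $\mathbf P$ be a parabolic subgroup with Levi quotient $\mathbf M$. Consider
$$\mathrm{Bun}_{\mathbf G}\xleftarrow{\ \mathfrak p\ }\mathrm{Bun}_{\mathbf P}\xrightarrow{\ \mathfrak q\ }\mathrm{Bun}_{\mathbf M},\qquad \mathrm{CT}=\mathfrak q_!\mathfrak p^*.$$
Let $\delta$ be the sum of the roots of the unipotent radical, viewed as a cocharacter of $Z_{\mathbf M}$. Write $W_d$ for its weight spaces. Let $\iota:X_{\mathbf M}\to X_{\mathbf G}$ come from the usual $L$-embedding, twisted as in [FS, IX.7.1] by the unramified cocycle with value $\delta(\sqrt q)^{\pm1}$ at Frobenius.

**2.1.2 Lemma.** — *The object $\mathrm{CT}(T_WA)$ has a finite $W_F^I$-equivariant filtration with graded pieces $T_{W_d}(\mathrm{CT}A)[\pm d]$. This filtration is functorial in $A$ and compatible with merging legs. After forgetting the Weil actions, it is functorial for $\hat{\mathbf G}$-equivariant maps in $W$.*

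*Proof.* We have $T_WA=h_{2!}(h_1^*A\otimes\mathcal S_W)$, where $\mathcal S_W$ is the Satake sheaf on the Hecke stack $\mathrm{Hck}^I_{\mathbf G}$. By base change, $\mathfrak p^*T_WA$ is computed on $\mathrm{Hck}^I_{\mathbf G}\times_{h_2}\mathrm{Bun}_{\mathbf P}$.

By [FS, VI.3.1], this stack is stratified by the parts $\mathrm{Hck}^{I,d}_{\mathbf P}$ of total degree $d$ of the Hecke stack of $\mathbf P$. Only finitely many strata meet the support of $\mathcal S_W$. Excision gives the filtration.

To compute a graded piece, factor the map from $\mathrm{Hck}_{\mathbf P}^{I,d}$ to $\mathrm{Bun}_{\mathbf M}$ as
$$\mathrm{Hck}_{\mathbf P}^{I,d}\xrightarrow{\ r\ }\mathrm{Bun}_{\mathbf P}\times_{\mathrm{Bun}_{\mathbf M},h_1}\mathrm{Hck}^{I,d}_{\mathbf M}\longrightarrow\mathrm{Hck}^{I,d}_{\mathbf M}\xrightarrow{\ h_2\ }\mathrm{Bun}_{\mathbf M}.$$
Locally $r$ is the map $\mathrm{Gr}_{\mathbf P}\to\mathrm{Gr}_{\mathbf M}$. Hence $r_!\mathcal S_W$ is the pullback of the local constant term of $\mathcal S_W$. By geometric Satake this constant term is $\mathcal S_{W_d}[\pm d]$, compatibly with fusion [FS, VI.9.6, VI.11, IX.7.1]. The projection formula and base change now give $T_{W_d}(\mathrm{CT}A)[\pm d]$.

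The $W_F^I$-equivariant objects form a full subcategory of $D(\mathrm{Bun}_{\mathbf M}\times(\mathrm{Div}^1)^I)$ that is stable under extensions [FS, IX.1]. So the filtration is equivariant. The stratification is compatible with merging legs, which gives the remaining assertions. ∎

From now on, $\mathcal E$ is tilting and central of degree $\kappa$. Its dual is tilting and central of degree $-\kappa$. Restriction to a Levi subgroup preserves tilting modules [Ja, II.E]. Hence $\iota^*\mathcal E$ is either zero, or tilting and central of degree $\kappa_M$.

**2.1.3 Proposition.** — *There is a natural isomorphism $\mathrm{CT}(\mathcal E*A)\simeq\iota^*\mathcal E*\mathrm{CT}(A)$.*

*Proof.* Since $\mathrm{CT}$ commutes with sums, we may fix one connected component of $X_{\mathbf G}$ and one of $X_{\mathbf M}$, and work with the corresponding factors. Choose $Y$ as in 2.1.1, containing the first component and the image of the second. There is an excursion morphism $e$ of some $\underline V$ whose restriction to $Y$ is a projector onto $\mathcal E$.

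By 2.1.2, $e$ acts on the filtered object $\mathrm{CT}(T_VA)$, and it induces $\iota^*e$ on the graded pieces. Form the filtered telescope of $e$, that is, the colimit of its iterates. The underlying object is $\mathrm{CT}(\mathcal E*A)$. The graded pieces are $(\iota^*\mathcal E)_d*\mathrm{CT}(A)[\pm d]$.

By centrality, $\delta$ acts on $\iota^*\mathcal E$ with weight $\langle\nu_\kappa,\delta\rangle$. This weight is zero, because $\delta$ lands in the derived group of $\hat{\mathbf G}$. So only $d=0$ contributes. ∎

**2.1.4 Proposition.** — *The functor $\mathcal E*$ preserves the objects that vanish outside the basic locus. It also preserves those that vanish on the basic locus.*

*Proof.* The second class is the right orthogonal of the first, and $\mathcal E^\vee*$ is left adjoint to $\mathcal E*$. So the first assertion for $\mathcal E^\vee$ implies the second for $\mathcal E$. We prove the first by induction on the semisimple rank.

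Let $A$ vanish outside the basic locus, and let $b$ be a non-basic point. Let $\mathbf P$ be its Harder–Narasimhan parabolic. Let $\mathcal C$ be the union of the components of $\mathrm{Bun}_{\mathbf M}$ whose slope differs from that of $b$ by a central element of $\mathbf G$.

Let $b'_M$ be a basic point of $\mathcal C$, with image $b'$ in $\mathrm{Bun}_{\mathbf G}$. Then $b'$ is non-basic. The map $\mathfrak p$ identifies $\mathfrak q^{-1}(\mathrm{Bun}_{\mathbf M}^{b'_M})$ with the stratum $\mathrm{Bun}^{b'}_{\mathbf G}$, and $\mathfrak q_!$ is an equivalence on this stratum [FS, III.5, V.2]. Thus, for any $B$, the stalk of $\mathrm{CT}(B)$ at $b'_M$ vanishes if and only if the stalk of $B$ at $b'$ does.

In particular $\mathrm{CT}(A)|_{\mathcal C}$ vanishes on the basic locus of $\mathrm{Bun}_{\mathbf M}$. The functor $\iota^*\mathcal E*$ translates components by $\kappa_M$, so it preserves $\mathcal C$ and its complement. By 2.1.3 and the induction hypothesis, $\mathrm{CT}(\mathcal E*A)|_{\mathcal C}$ also vanishes on the basic locus. Hence $\mathcal E*A$ vanishes at $b$. ∎

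**2.1.5** *Jacquet functors.* — We now have an endofunctor $E=j^*(\mathcal E*j_!-)$ of $\prod_\alpha D(G_\alpha)$. The functor $E^\vee$ defined by $\mathcal E^\vee$ is adjoint to it on both sides. Write $E_M$ for the functor defined by $\iota^*\mathcal E$.

Consider the basic points of $\mathrm{Bun}_{\mathbf M}$ whose slope is central in $\mathbf G$. Above such a point, $\mathrm{Bun}_{\mathbf P}$ is the classifying stack of a parabolic subgroup of some $G_\alpha$, and every parabolic subgroup arises in this way. The restriction $r_P$ of $\mathrm{CT}\circ j_!$ to these points is therefore the Jacquet functor, up to a twist by a character. It is exact. Propositions 2.1.3 and 2.1.4 give
$$r_P\circ E\simeq E_M\circ r_P.\tag{1}$$

### 2.2 A vanishing theorem

Let $\mathsf A$ be the central lattice in $G_\alpha$ obtained by evaluating the $F$-rational central cocharacters at a uniformizer. It is cocompact in the center.

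**2.2.1 Theorem.** — *Let $V$ be a representation of $\hat{\mathbf G}$, let $J_0\subset G_\alpha$ be an open pro-$p$ subgroup, and let $\omega$ be a character of $\mathsf A$. If $\pi$ is $\mathrm{ind}_{J_0}^{G_\alpha}\Lambda$ or $\mathrm{ind}_{J_0\mathsf A}^{G_\alpha}\omega$, then $j^*T_V(j_!\pi)$ lies in degrees $\ge0$.*

Fix an algebraically closed perfectoid field $\Omega\supset\overline{\mathbb F}_q$ with value group $\mathbb R_{>0}$, and a pseudo-uniformizer $\varpi$. We begin with two lemmas on rigid spaces over $\Omega$.

**2.2.2 Lemma.** — *Let $X$ be a smooth affinoid of pure dimension $d$, and let $N\subset X$ be a Weierstrass domain. The cone of $R\Gamma_c(N,k)\to R\Gamma_c(X,k)$ lies in degrees $\ge d$.*

*Proof.* By induction we may assume that $N$ is defined by one inequality $|f|\le1$. Put $X_t=\{|f|\le t\}$ and $X_{<t}=\bigcup_{s<t}X_s$.

Choose an affine formal model of $X_t$ on which $f/c$ is regular, where $|c|=t$. Let $\bar X$ be its special fiber and put $\Psi=R\mathrm{sp}_*k$. The model is algebraizable with smooth generic fiber [El], and $\Psi$ is the complex of nearby cycles [Be]. Hence $\Psi[d]$ is perverse [HS, §6]. We also have $R\Gamma_c(X_t,-)=R\Gamma_c(\bar X,R\mathrm{sp}_*-)$ by [Hu, 3.5 and 5.7].

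The complement of $X_{<t}$ in $X_t$ is the closure of the open set $\{|f|=t\}$. Its constant sheaf is the derived direct image of $k$ from that open set. So $R\mathrm{sp}_*$ takes it to $Ru_*u^*\Psi$, where $u$ is the open immersion $\{f/c\ne0\}\to\bar X$.

Both $\Psi$ and $Ru_*u^*\Psi$ lie in perverse degrees $\ge d$. Artin's theorem on the affine scheme $\bar X$ therefore shows that $H^i_c(X_t)=0$ for $i<d$, and that $H^d_c(X_{<t})\to H_c^d(X_t)$ is injective.

For $t\geq1$, let $Q_t$ be the kernel of $H_c^d(X_1)\to H_c^d(X_t)$. We have just seen that $Q_t=\bigcup_{s<t}Q_s$ for $t>1$. By overconvergence, $H^d(X_t)=\varinjlim_{s>t}H^d(X_s)$. These groups are finite-dimensional [Be], so Poincaré duality gives $Q_t=\bigcap_{s>t}Q_s$. The increasing family $Q_t$ of finite-dimensional spaces is thus locally constant. Since $Q_1=0$, it is zero. Take $t$ large. ∎

**2.2.3 Lemma.** — *Let $(Y_i)$ be a cofiltered system of quasi-compact separated rigid spaces, étale over a closed polydisc, with surjective finite étale transition maps. Suppose that $\tilde Y=\varprojlim Y_i^{\rm perf}$ admits a closed immersion $h=(h_1,\dots,h_n)$ into a perfectoid closed unit polydisc. Then $Y_i$ is affinoid for large $i$.*

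*Proof.* After replacing the $h_a$ by $p$-th powers, we may assume that their reductions $\bar h_a$ are sections of $\mathcal O^+/\varpi$ on $Y=Y_i$.

By [BL, §5], $Y$ has a separated formal model $\mathfrak Y$ that is quasi-finite over an admissible blow-up of a formal affine space. So $\mathfrak Y$ carries an invertible open ideal $\mathcal I$ that is ample on $\mathfrak Y_0=\mathfrak Y\bmod\varpi$. The existence of such an ideal is preserved by admissible blow-ups. We may thus assume that the $\bar h_a$ define a morphism $\bar h:\mathfrak Y_0\to\mathbb A^n$.

*The morphism $\bar h$ is proper.* Let $\eta$ be a generic point of $\mathfrak Y_0$. Let $v$ be a valuation ring of its residue field that has a center on $\mathbb A^n$. It suffices to find a center for $v$ on $\mathfrak Y_0$. Choose a point $\mathrm{Spa}(L,\mathcal O_L)\to\tilde Y$ specializing to $\eta$. Extend $v$ to the residue field of $L$, and let $L^+\subset\mathcal O_L$ be the preimage of this extension. Then $L^+$ contains $\mathcal O_\Omega$ and the $h_a$. Since $h$ is a closed immersion, the point extends to $\mathrm{Spa}(L,L^+)\to\tilde Y$. Its specialization is the required center.

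*A power of $\bar h$ lifts.* Serre's theorem gives $H^1(\mathfrak Y_0,\mathcal I^e/\varpi\mathcal I^e)=0$ for some $e>0$. (To apply it, descend $\mathfrak Y_0$ to a flat scheme over an Artinian subring of $\mathcal O_\Omega/\varpi$.) Hence all sections of $\mathcal I^e/\varpi^N\mathcal I^e$ lift to $\mathcal I^e$, for every $N$.

Choose $c$ with $\varpi^c\in\mathcal I^e$, and choose $N=p^r>c$. As we are in characteristic $p$, the power $\bar h_a^{N}$ is a well-defined section of $\mathcal O/\varpi^N$. Lift $\varpi^c\bar h_a^N$ to $\mathcal I^e$ and divide by $\varpi^c$. This gives a function on $\mathfrak Y$ congruent to $\bar h_a^N$ modulo $\varpi$.

These functions define a proper morphism from $\mathfrak Y$ to a formal affine space, hence a proper morphism from $Y$ to a polydisc. Its product with the given étale morphism is proper and quasi-finite, hence finite. So $Y$ is affinoid. ∎

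**2.2.4** *The shtuka space.* — Fix an untilt $\Omega^\sharp$, the corresponding point $\infty$ of the curve, and a uniformizer $\xi$ of $B^+_{\rm dR}$. Let $\mathcal P$ and $\mathcal P'$ be the basic $\mathbf G$-bundles indexed by $\alpha$ and $\alpha'$. Trivialize them on the formal neighborhood of $\infty$.

Choose an embedding $\mathbf G\subset\mathrm{SL}(V_0)$ and a large integer $m$. Let $\mathrm{Sht}$ be the space of modifications $\mathcal P\dashrightarrow\mathcal P'$ at $\infty$ whose pole on $V_0$ has order at most $m$. Expansion at $\infty$ gives maps
$$\mathrm{Sht}\to\mathbf G(B_{\rm dR})\to\mathrm{Gr}.$$
The composite is a $G_\alpha$-torsor over an open subset of a finite union of Schubert varieties. We take $m$ so large that this union contains the support of $\mathcal S_V$. By [FS, IX.3], the stalk of $T_V(j_!\mathrm{ind}_{J_0}^{G_\alpha}\Lambda)$ at $\alpha'$ is $R\Gamma_c(\mathrm{Sht}/J_0,\mathcal S_V)$, up to replacing $V$ by its dual.

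Put $\mathcal H=\mathcal Hom(V_{0,\mathcal P},V_{0,\mathcal P'})(m\infty)$. Then $\mathrm{Sht}$ is closed in the Banach–Colmez space $\mathrm{BC}(\mathcal H)$. Indeed, $\mathbf G$ is closed in $\mathrm{End}(V_0)$, its equations can be checked on the expansion at $\infty$, and the vanishing of an element of $B_{\rm dR}$ is a closed condition [SW, 19.1].

Let $\mathbb D=\mathrm{BC}(\mathcal O(1))$. It is a perfectoid open disc, and its closed discs centered at $0$ are subgroups [FS, II.2.2]. Consider a quotient of a power of $\mathbb D$ by a finite-dimensional $F$-vector space. Such a quotient is an increasing union of quasi-compact open subsets $\mathbb B/\Gamma$, where $\mathbb B$ is a closed polydisc and $\Gamma$ is a pro-$p$ group. We will use two such quotients.

- For $m$ large, $\mathcal H$ has slopes $\ge1$, so there is an exact sequence $0\to\mathcal O^{N'}\to\mathcal O(1)^N\to\mathcal H\to0$ [FS, II.3.1]. Thus $\mathrm{BC}(\mathcal H)=\mathbb D^N/F^{N'}$.
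- The map $(x_i)\mapsto\sum x_i\xi^i$ identifies $B^+_{\rm dR}/\xi^n$ with $\mathbb D^n/F^n$.

**2.2.5** *Cells.* — For a dominant $\lambda$, let $\mathrm{Gr}_\lambda$ be the orbit of $\xi^{-\lambda}$. It projects onto a flag variety $\mathbf G/\mathbf P_\lambda$. The preimage $S$ of the Bruhat cell of $w$ is an Iwahori orbit. Root subgroups identify $S$ with a product of spaces $B^+_{\rm dR}/\xi^{n}$, of total dimension $d\le\dim\mathrm{Gr}_\lambda$. In particular $S=\mathbb D^d/F^d$.

Let $Z$ be the union of the smaller Schubert varieties and of the preimage of the closure of the Bruhat cell. It is closed, and $S$ is open in $Z$. We need equations for $Z\setminus S$.

Let $V_\eta$ be irreducible with regular highest weight $\eta$ and highest weight vector $v_\eta$. For $g\in\mathbf G(B_{\rm dR})$ above $Z$, the operator $\xi^{\langle\eta,\lambda\rangle}g$ on $V_\eta$ is integral. Let $\bar g$ be its reduction modulo $\xi$. Above the smaller Schubert varieties, $\bar g=0$, because $\eta$ is regular. Above a point $x\mathbf P_\lambda$ of the flag variety, the image of $\bar g$ is spanned by $x\mathbf P_\lambda v_\eta$.

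Let $f(g)\in V_\eta^*$ be the composite of $\bar g$ with the coordinate of extremal weight $w\eta$. This Plücker coordinate vanishes on $\mathbf By\mathbf Bv_\eta$ unless $y\geq w$, and it is nowhere zero on $\mathbf Bwv_\eta$. So $f$ vanishes exactly above $Z\setminus S$.

**2.2.6** *Proof of Theorem 2.2.1.* — Take first $\Lambda=k$. Let $U=\mathrm{Sht}\cap(\mathbb B/\Gamma)$, with $\mathbb B/\Gamma\subset\mathrm{BC}(\mathcal H)$ as in 2.2.4. Let $J\subset J_0$ be an open subgroup that stabilizes $U$ and preserves a supremum norm on $V_\eta^*$. We claim that
$$R\Gamma_c(U/J,\mathcal S_V)\ \text{lies in degrees}\ \ge0.\tag{2}$$

The Verdier dual of $\mathcal S_V$ is again a Satake sheaf. It is therefore an iterated extension of objects $j_{S!}k[n]$, where $S$ is a cell and $n\ge\dim S$. By duality, it suffices to prove that $R\Gamma(U/J,j_{S!}k)$ lies in degrees $\le d=\dim S$.

Write $U_S\subset U_Z$ for the preimages of $S\subset Z$ in $U$, and put $N_\epsilon=\{|f|\le\epsilon\}\subset U_Z$. These are $J$-stable quasi-compact open subsets of $U_Z$, with intersection $U_Z\setminus U_S$. Continuity and excision give
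$$R\Gamma(U/J,j_{S!}k)=\varinjlim_\epsilon R\Gamma\big(U_S/J,\ (N_\epsilon\cap U_S)/J;\ k\big).$$
The space $U_S/J$ is étale over $S$, hence cohomologically smooth of dimension $d$. By Poincaré duality, it is enough to show that the cone of
$$R\Gamma_c((N_\epsilon\cap U_S)/J,k)\to R\Gamma_c(U_S/J,k)\tag{3}$$
lies in degrees $\ge d$. Compactly supported cohomology commutes with increasing open unions. So we may replace $S$ by an open subset $\mathbb B'/\Gamma'$, where $\mathbb B'\subset\mathbb D^d$ is a closed polydisc.

Consider
$$\tilde Y=\{(x,s)\in\mathbb B\times\mathbb B'\ :\ x\text{ maps into }\mathrm{Sht},\text{ and }x,s\text{ have the same image in }\mathrm{Gr}\}.$$
It is closed in $\mathbb B\times\mathbb B'$. It is also a $\Gamma$-torsor over
$$U\times_{\mathrm{Gr}}\mathbb B'=\varprojlim_{J'\subset J}\,(U/J')\times_{\mathrm{Gr}}\mathbb B'.$$
Each term of this limit is quasi-compact, separated and étale over $\mathbb B'$, and finite étale covers of the limit descend to a finite level. Hence $\tilde Y=\varprojlim Y_i^{\rm perf}$ for a system as in Lemma 2.2.3. The $Y_i$ are therefore smooth affinoids of dimension $d$, for large $i$.

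The preimage $\tilde N$ of $N_\epsilon$ is a Weierstrass domain in the untilt of $\tilde Y$. By the approximation lemma [S1, Cor. 6.7], it is Weierstrass in $\tilde Y$. It thus comes from a Weierstrass domain in some $Y_i$. By Lemma 2.2.2 and passage to the colimit, the cone of $R\Gamma_c(\tilde N,k)\to R\Gamma_c(\tilde Y,k)$ lies in degrees $\ge d$. The cone of (3) is a direct summand of this one, since $\tilde Y$ is obtained by successive torsors under pro-$p$ groups. This proves (2).

For $\Lambda=\overline{\mathbb Q}_\ell$, choose a lattice in $V$. The integral version of the complex in (2) is derived $\ell$-complete, and its reduction lies in degrees $\geq0$. So (2) holds integrally, hence rationally.

For both coefficient fields, $R\Gamma_c(\mathrm{Sht}/J_0,\mathcal S_V)$ is the colimit of the complexes attached to quasi-compact open subsets [FS, IX.3]. Given a class of negative degree, choose $U$ so large and $J$ so small that its pullback to $\mathrm{Sht}/J$ comes from $U/J$. This pullback vanishes by (2). Pullback is injective because $J_0$ is pro-$p$. This settles the case of $\mathrm{ind}_{J_0}^{G_\alpha}\Lambda$.

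Finally, let $\chi$ be an $F$-rational character of $\mathbf G$. Two points of $\mathrm{Sht}$ induce modifications $\chi_*\mathcal P\dashrightarrow\chi_*\mathcal P'$ that differ by an element of $F^\times$. Taking valuations gives a locally constant map from $\mathrm{Sht}/J_0$ to a lattice, on which $\mathsf A$ acts freely by translations. So $\mathrm{Sht}/J_0\to\mathrm{Sht}/J_0\mathsf A$ has an open and closed section. The complex attached to $\mathrm{ind}_{J_0\mathsf A}^{G_\alpha}\omega$ is then a direct summand of the one just treated. ∎

### 2.3 Exactness

**2.3.1** *Proof of Theorem 1.2.1 over a field.* — Cuspidality is preserved, by (1). It suffices to show that $E\pi$ lies in degrees $\ge0$ for all representations $\pi$ and all central tilting $\mathcal E$. Applying this to $\mathcal E^\vee$ and using adjunction then gives the opposite bound. We argue by induction on the semisimple rank.

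The complexes $E\pi$ are uniformly bounded below. Over $k$ this is clear from the formula for $T_V$. Over $\overline{\mathbb Q}_\ell$ it follows from Theorem 2.2.1, since $\pi$ has a projective resolution whose length is bounded by the rank.

Suppose that the lowest degree occurring in the $E\pi$ is $-a<0$. The functor $\Phi=H^{-a}\circ E$ is then non-zero and left exact, and it commutes with filtered colimits. By (1) and the induction hypothesis, its values are cuspidal. Choose a non-zero finitely generated subrepresentation $\sigma$ of some $\Phi(\pi)$.

Adjunction, tested on injective objects, shows that $E^\vee\sigma$ lies in degrees $\le a$. Put $\tau=H^a(E^\vee\sigma)$. Then
$$\mathrm{Hom}(\tau,\pi')=\mathrm{Hom}(\sigma,\Phi(\pi'))\quad\text{for all }\pi'.$$
So $\tau\ne0$, and $\tau$ is cuspidal by (1).

Moreover $\tau$ is finitely generated. Indeed, the map $\sigma\to\Phi(\tau)$ corresponding to the identity lands in $\Phi(\tau')$ for some finitely generated $\tau'\subset\tau$. The identity of $\tau$ then factors through $\tau'$.

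Let $\rho$ be an irreducible quotient of $\tau$. It is cuspidal, and $\Phi(\rho)\ne0$. By [Vi, II.2.7–2.8], $\rho$ is admissible, has a central character, and has matrix coefficients that are compactly supported modulo the center. A non-zero smooth linear form therefore embeds $\rho$ in some $\mathrm{ind}_{J_0\mathsf A}^{G_\alpha}\omega$.

By left exactness, $\Phi$ does not vanish on this induced representation. But $E$ is a direct summand of $j^*T_Vj_!$, so this contradicts Theorem 2.2.1. ∎

**2.3.2** *Integral coefficients.* — A bundle over $\overline{\mathbb Z}_\ell$ descends to the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$. Let $\pi$ be a smooth $\mathcal OG_\alpha$-module. A non-basic stalk of $\mathcal E*j_!\pi$ vanishes after derived tensor product with $k$ and with $\overline{\mathbb Q}_\ell$. So it is zero.

By 2.3.1, $E\pi$ is in degree $0$ if $\ell$ is invertible on $\pi$, or if the maximal ideal of $\mathcal O$ kills $\pi$. By extensions and filtered colimits, the same holds when $\pi$ is torsion. If $\pi$ is torsion-free, the sequence
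$$0\to\pi\to\pi[1/\ell]\to\pi[1/\ell]/\pi\to0$$
shows that $E\pi$ lies in degrees $\ge0$. Hence $E$ is left exact, and it is exact by adjunction.

The proper Jacquet modules of $E\pi$, for $\pi$ cuspidal, vanish after the same two derived tensor products, by (1). So they are zero. Since $E$ is $\mathcal O$-linear, these conclusions pass to modules over any $\mathcal O$-algebra. This completes the proof of Theorem 1.2.1. ∎

### 2.4 Construction of central bundles

We return to the settings (a) and (b), and put $C=C_\phi$.

**2.4.1** *The stack $X_\phi$.* — We have $X_\phi=[Z_\phi/C]$, where $Z_\phi$ is the affine scheme of extensions of $\phi$. In setting (a), these are Weil–Deligne pairs. The group $C$ is smooth over $\Lambda$, its neutral component $C^\circ$ is reductive, and $\pi_0(C)$ is constant of order invertible in $\Lambda$.

The scheme $Z_\phi$ is a finite union of open and closed *pieces*. Two extensions lie in the same piece when they agree modulo $C^\circ$. Each piece contains a $\Lambda$-point $\varphi_0$, without monodromy, that normalizes a Borel pair of $C^\circ$. In setting (a), it suffices to modify Frobenius by an element of $C^\circ$. In setting (b), these facts are in [DHKM, Thm. 3.4 and §4].

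In setting (b), $C$ is the group of fixed points of a finite solvable group of order prime to $\ell$. Call a $C_k$-module tilting if its restriction to $C_k^\circ$ is tilting. We use the following facts from [FS, §VIII.5].

- Tilting $\hat{\mathbf G}_k$-modules restrict to tilting $C_k$-modules.
- Their restrictions generate $\mathrm{Perf}(BC_k)$ under cones and retracts.
- The group $\pi_1(C^\circ)$ has no $\ell$-torsion.

The last fact reduces by induction to an automorphism of prime order $r\neq\ell$ of a simply connected group. There, the torsion in the fundamental group of the fixed points is an $r$-group.

**2.4.2 Lemma.** — *Every tilting $C_k$-module $T$ defines a tilting bundle on $X_{\phi,k}$.*

*Proof.* Tilting $C_k$-modules have no higher extensions, so their bounded homotopy category embeds fully faithfully in $\mathrm{Perf}(BC_k)$. By the generation statement, $T$ is a retract, in this homotopy category, of a bounded complex of restricted tilting $\hat{\mathbf G}_k$-modules. Since $T$ sits in one degree, it is a direct summand of the term of degree $0$. ∎

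*Proof of Corollary 1.2.2.* A representation of $\pi_0(C)$ is tilting, and all cocharacters act trivially on it. Its $Z_{\mathbf G}$-eigenspaces have characters $\kappa$ of finite order, for which $\nu_\kappa=0$. So they define central tilting bundles, and Theorem 1.2.1 applies. ∎

Put $C^\flat=C^\circ Z_{\mathbf G}$.

**2.4.3 Proposition.** — *Suppose that $\phi$ is fully relevant for $G_\kappa$. Then there is a $C^\flat$-equivariant line bundle $\mathcal L$ on $Z_\phi$ such that:*

1. *$Z_{\mathbf G}$ acts on $\mathcal L$ through $\kappa$;*
2. *every cocharacter $y$ that fixes a geometric point acts on the fiber with weight $\langle\nu_\kappa,y\rangle$;*
3. *in setting (b), $\mathcal L_k$ is a direct summand of $T\otimes\mathcal O$ for a tilting $C^\flat_k$-module $T$.*

*Proof.* We work on one piece. Let $\varphi_0$ be as in 2.4.1, and let $T_C$ be the torus of the Borel pair. Let $W_F$ act through $\varphi_0$, and put $S=(T_C^{W_F})^\circ$.

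*Step 1: a weight $\mu$.* The centralizer of $S$ in ${}^L\mathbf G$ is a Levi subgroup through which $\varphi_0$ factors [Bo, 3.5]. Since $\varphi_0$ is relevant, $\kappa$ extends to a character of $Z_{\mathbf G}S$ that equals $\nu_\kappa$ on $S$. Choose $\mu\in X=X^*(T_C)$ that agrees with this character on $T_C\cap Z_{\mathbf G}S$.

Let $C_{\rm sc}$ be the simply connected cover of the derived group of $C^\circ$. Let $P$ be the character lattice of its maximal torus $T_{\rm sc}$. Write $\mathfrak a$ for the augmentation ideal of $\mathbb Z[W_F]$. Since $W_F$ permutes the fundamental weights, $P/\mathfrak aP$ is free. It is the character group of the torus $T_{\rm sc}^{W_F}$. This torus maps into $S$ and into the derived group of $\hat{\mathbf G}$, so $\mu$ is trivial on it. Therefore
$$\mu|_{T_{\rm sc}}\in\mathfrak aP.\tag{4}$$

We record a remark for checking property 2. Suppose that $y$ centralizes a parameter in our piece. Its image in the abelianization of $C^\circ$ is $W_F$-invariant, so it is the image of a rational cocharacter of $S$. Hence a rational character of $C^\circ$ that equals $m\nu_\kappa$ on $S$ takes the value $m\langle\nu_\kappa,y\rangle$ on $y$.

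Say that a $C^\circ$-equivariant line bundle has *level* $m$ if it satisfies properties 1 and 2 for $m\kappa$, with $Z_{\mathbf G}$ replaced by $Z_{\mathbf G}\cap C^\circ$. Levels add under tensor product. We want level $1$.

*Step 2: a bundle of level $N$.* Let $N$ be the index of the image of $X$ in $P$. This is the order of the torsion of $\pi_1(C^\circ)$. By (4), $N\mu$ is congruent modulo $\mathfrak aX$ to a weight $\chi$ that is trivial on $T_{\rm sc}$. Then $\chi$ is a character of $C^\circ$. Elements of $\mathfrak aX$ vanish on $T_C^{W_F}$, so $\chi$ defines a line bundle of level $N$.

*Step 3: a bundle of level $n$.* Let $n$ be the order of the image of $I_F$ in $\mathrm{Aut}(X)$. It is $1$ in setting (a) and a power of $\ell$ in setting (b). Let $\mu'$ be the sum of the $n$ translates of $\mu$ under this image. Let $\theta$ be conjugation by $\varphi_0(\mathrm{Fr})$. The norm operator kills the inertial part of $\mathfrak a$ and commutes with $\theta$. So (4) gives
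$$\mu'|_{T_{\rm sc}}=\lambda-\lambda\circ\theta\quad\text{for some }\lambda\in P.$$

Put $\tilde C=C_{\rm sc}\times Z(C^\circ)^\circ$, and let $\Delta$ be the kernel of $\tilde C\to C^\circ$. Extend $\lambda$ trivially to the second factor. The weight $\chi'=\mu'-\lambda+\lambda\circ\theta$ is trivial on $T_{\rm sc}$, so it is a character of $\tilde C$. Define a line bundle $L$ on $C^\circ$, with an action of $\tilde C$, by
$$L=(\tilde C\times\mathbb A^1)\big/\big((dg,z)\sim(g,\lambda(d)z),\ d\in\Delta\big),\qquad c\cdot(g,z)=(cg\theta(c)^{-1},\chi'(c)z).$$
A central element $t\in\tilde C$ with $t\theta(t)^{-1}\in\Delta$ acts on every fiber by $\lambda(t\theta(t)^{-1})\chi'(t)=\mu'(t)$. In particular $\Delta$ acts trivially. So $L$ is equivariant for the $\theta$-twisted conjugation action of $C^\circ$, and $Z_{\mathbf G}\cap C^\circ$ acts by $n\kappa$.

If $y$ fixes a point of $C^\circ$, some multiple of $y$ lifts to $\tilde C$ and fixes the lifts of this point. So $y$ acts on the fiber with weight $\langle\chi',y\rangle$. On $S$ we have $\chi'=\mu'=n\nu_\kappa$. The pullback of $L$ under $\varphi\mapsto\varphi(\mathrm{Fr})\varphi_0(\mathrm{Fr})^{-1}$ therefore has level $n$. In setting (a), this is the bundle we want.

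*Step 4: tilting.* Now take setting (b) and work over $k$. Each $\Gamma(C^\circ,L^m)$ is a direct summand of $\mathcal O(\tilde C)$, twisted by a character. So it has a good filtration [Ja, II.4.20–4.21].

Multiplication gives a surjection of $C^\circ$-algebras
$$\bigoplus_{m\ge0}\Gamma(L^m)\otimes_k\Gamma(L^{-m})\longrightarrow\mathcal O(C^\circ)[t].$$
By geometric reductivity [MFK, App. 1C], for all large $s$ and $m=\ell^s$, the invariant $t^m$ lifts to an invariant. We may take this lift in $M\otimes M'$, where $M\subset\Gamma(L^m)$ and $M'\subset\Gamma(L^{-m})$ are finite-dimensional submodules with good filtrations.

The resulting map $M'^*\to M$ goes from a module with a Weyl filtration to one with a good filtration. It therefore factors through a tilting module $T$ [Ja, II.E]. We get equivariant maps $L^m\to T\otimes\mathcal O\to L^m$ whose composite is the identity.

*Step 5: conclusion.* Since $N$ is prime to $\ell$, we can write $1=uN+u'\ell^sn$. The bundle $\chi^u\otimes L^{u'\ell^s}$ has level $1$. Tilting modules are stable under tensor products and duals, so its reduction is a direct summand of some $T\otimes\mathcal O$ with $T$ tilting. We may assume that $Z_{\mathbf G}\cap C^\circ$ acts on $T$ by $\kappa$.

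The group $Z_{\mathbf G}$ acts trivially on $Z_\phi$. In both settings, letting it act by $\kappa$ extends the equivariant structures to $C^\flat$. Taking all pieces together gives $\mathcal L$. ∎

**2.4.4** *Proof of Theorem 1.1.3.* — Let $\mathcal E$ be the direct image of $\mathcal L$ under the finite étale map $[Z_\phi/C^\flat]\to X_\phi$. Its rank $r=[C:C^\flat]$ is invertible in $\Lambda$. It is central of degree $\kappa$, because $\nu_\kappa$ is invariant under conjugation by $C$. In setting (b), $\mathcal E_k$ is a direct summand of the bundle defined by the tilting module $\mathrm{Ind}_{C^\flat}^CT$. So $\mathcal E$ is tilting, by Lemma 2.4.2.

Define $\mathrm{JL}=\mathcal E*$ and $\mathrm{LJ}=\mathcal E^\vee*$. By Theorem 1.2.1, these are exact functors between the required abelian categories, and they preserve cuspidality. They are biadjoint and $\mathcal O(X_{\mathbf G})$-linear, because the action is monoidal.

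The trace shows that $\mathcal O_{X_\phi}$ is a direct summand of $\mathcal E\otimes\mathcal E^\vee$, and that it is the whole bundle when $r=1$. Since $\mathcal O_{X_\phi}$ acts as the identity on $\mathrm{Rep}_\phi$, the theorem follows. ∎

**2.4.5** *Proof of Example 1.1.4 ii).* — Here $\hat{\mathbf G}=\mathrm{Sp}(V)$ and $Z_{\mathbf G}=\mu_2$. Write $V=\bigoplus\sigma\otimes V_\sigma$ as a representation of $K_F$.

Suppose that $\dim V_\sigma$ is even whenever $\sigma^\vee$ is $W_F$-conjugate to $\sigma$. Then $V\simeq\tau\oplus\tau^\vee$ for a $W_F$-invariant representation $\tau$ of $K_F$. This $\tau$ extends to $W_F$ [D1, §2.4]. So $\phi$ has an extension that factors through the Siegel Levi subgroup, and this extension is not relevant for the non-split form.

If $\phi$ is fully relevant, there is thus a $\sigma$ that is conjugate to $\sigma^\vee$ and has $\dim V_\sigma$ odd. Consider the character $\det V_\sigma$ of $C$. It is tilting, and it is non-trivial on $\mu_2$.

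Let $y$ centralize an extension of $\phi$. Its weight on $\det V_\sigma$ equals its weight on $\det V_{\sigma^\vee}$, by conjugacy. The symplectic form shows that these two weights are opposite, so they are zero. Hence $\det V_\sigma$ defines a central tilting line bundle of non-trivial degree. Theorem 1.2.1, applied to this bundle and its inverse, gives the equivalence. ∎
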